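\documentclass[12pt]{article}
\usepackage{a4wide,theorem,amsmath,amssymb,times}
\theoremstyle{change}
\theorembodyfont{\sl}
\newtheorem{thm}[subsection]{Theorem.}
\newtheorem{prop}[subsection]{Proposition.}
\newtheorem{lem}[subsection]{Lemma.}
\newtheorem{cor}[subsection]{Corollary.}
\theorembodyfont{\rmfamily}
\newtheorem{defi}[subsection]{Definition.}
\newtheorem{rem}[subsection]{Remark.}
\newenvironment{prf}[1]{\trivlist\item[\hskip\labelsep{\bf #1.}]}%
{\hspace*{\fill}$\square$\endtrivlist}
\newenvironment{proof}{\begin{prf}{Proof}}{\end{prf}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\Af}{\mathbb A_{\rm f}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\discr}{\mathrm{discr}}
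\newcommand{\go}{\mathfrak o}
\newcommand{\gc}{\mathfrak c}
\newcommand{\cX}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\bH}{\mathbf H}

\begin{document}
\title{A sharp Andr\'e-Oort bound for Hilbert modular surfaces\\
in every characteristic.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}
We begin by explaining what the Andr\'e-Oort problem becomes over a
field of arbitrary characteristic. Fix a real quadratic field $K$, a
fractional ideal $\gc$ of $K$ and an integer $n\geq3$. Let $S$ be the
moduli scheme over $\ZZ[1/n]$ of abelian surfaces $A$ with an action
of $O_K$, a $\gc$-polarization in the sense of \cite{DP}, and an
$O_K$-linear isomorphism $(O_K/nO_K)^2\to A[n]$. Throughout, $k$ is an
algebraically closed field of characteristic $p\geq0$ in which $n$ is
invertible; $p$ may ramify in $K$. Abelian varieties of CM type have
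potentially good reduction. Hence, once a morphism from the ring of
algebraic integers to $k$ is chosen, every CM point $x$ in $S(\Qbar)$
has a reduction $\bar x$ in $S(k)$.

\begin{defi}
The {\sl CM cycle} of $x$ is the set of reductions of all conjugates
of $x$ over $\QQ$. It does not depend on the chosen morphism. A
{\sl CM set} in $S(k)$ is a non-empty finite union of CM cycles.
\end{defi}

\begin{defi}
An irreducible closed curve in $S_k$ is {\sl special} if the abelian
surface at its geometric generic point has endomorphism algebra larger
than $K$, or if $p>0$ and that surface is not ordinary.
\end{defi}

For $p=0$ the special curves are the curves of Hodge type. Edixhoven
\cite{Ed} proved, under the generalized Riemann hypothesis (GRH), that
no other curve contains infinitely many CM points. Equivalently, a
curve without special components contains only finitely many CM
cycles. It is this second form that makes sense for $p>0$, where every
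ordinary point of $S(\overline{\FF}_p)$ is the reduction of a CM point.

Let us review the later work. In characteristic zero, GRH was removed
from Edixhoven's theorem by Daw and Yafaev \cite{DY}, and the
Andr\'e-Oort conjecture is now known for all Shimura varieties
\cite{PST}. Binyamini and Masser \cite{BM} gave an effective version
for non-compact curves in Hilbert modular surfaces; for recent progress
on effectivity see \cite{Pila}. The problem for reductions of Galois
orbits is due to Edixhoven and Richard \cite{ER}, who solved it for the
product of two modular curves modulo a fixed prime, under GRH for
quadratic fields. Richard \cite{Ri} let the prime vary and treated one
modular curve over $\ZZ$. The analogue for abelian schemes is proved in
\cite{BRU}.

In this article we prove a quantitative theorem whose constants do not
depend on $p$. A curve of degree $d$ without special components
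contains, up to a logarithmic factor, at most $d^{1/3}N^{5/6}$ points
of a CM set with $N$ elements. In particular the CM cycles lying on the
curve have at most about $d^2$ points altogether, and the exponent $2$
is optimal. There is no condition on the type of reduction or on the
field of definition of the curve. What is new here is the case of
positive characteristic, together with the uniformity in $p$. The two
statements may be compared with the bounds for roots of unity on curves
of Garc\'\i a and Voloch \cite{GV} and of Beukers and Smyth \cite{BS}.

We do not assume GRH. In its place we use the zero-free half-plane for
Dedekind zeta functions obtained this year (Theorem~\ref{qrh}). That
result is so far available in preprints. It is used only through
Corollary~\ref{primes}, which is also a consequence of GRH.

The article is organized as follows. Section~\ref{main} states the
results, and Section~\ref{endo} collects facts on endomorphisms. As in
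\cite{Ed}, the proof confronts the Galois action at small split primes
with the geometry of Hecke correspondences. We do not need Hecke images
of a curve to be irreducible, a property that is hard to control
uniformly in characteristic $p$. We follow formal branches instead.
Section~\ref{mono} shows that a branch of a non-special curve is
preserved by only a bounded number of isogenies. Section~\ref{inter}
deduces that a finite set whose points have many Hecke neighbours in
the set has few points on such a curve.

It remains to produce these neighbours. Section~\ref{galois} does so
when the CM cycle is not too small compared with the discriminant. This
leaves supersingular reduction at a small prime, where the number of
points is bounded in terms of $p$ while the least split prime can be
arbitrarily large. Section~\ref{ss} shows that the CM cycle then
contains a full orbit of a semisimple adelic group.
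Section~\ref{final} combines these results.

\section{The main results.}\label{main}
The Hodge line bundle $\cL$ extends to an ample line bundle on the
minimal compactification of $S$, which is projective over $\ZZ[1/n]$
(see \cite{Ch90,DP,FC}). The {\sl degree} of a reduced closed curve in
$S_k$ is the degree of $\cL$ on its closure. For an irreducible curve,
this is the degree of the Hodge bundle of the semi-abelian scheme over
its smooth projective model.

\begin{thm}\label{thmA}
There is a number $c$, depending only on $K$, $\gc$ and $n$, with the
following property. Let $k$ be any algebraically closed field in which
$n$ is invertible. Let $C\subset S_k$ be a reduced closed curve of
degree $d$ without special components, and let $\Sigma\subset S(k)$ be
a CM set with $N$ elements. Then:
$$
|C\cap\Sigma|\leq c\,d^{1/3}N^{5/6}(\log 2N)^{200}.
$$
\end{thm}

\begin{thm}\label{thmB}
There is a number $c$, depending only on $K$, $\gc$ and $n$, such that
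for $k$ and $C$ as above the union of all CM cycles contained in $C$
has at most $c\,d^2(\log 2d)^{1200}$ points.
\end{thm}

Taking inverse images, with $n=3$ or $n=4$, gives the same statements
without level structure and in all characteristics. Theorem~2.1 of
\cite{Ed} follows by applying Theorem~\ref{thmB}, with $k=\Qbar$, to
the union of the conjugates of a curve. We have not tried to optimize
the powers of the logarithms.

\begin{rem}
The exponent $2$ in Theorem~\ref{thmB} is optimal. Suppose that $p=0$
or that $p$ splits in $K$. Take CM points whose quartic CM fields are
not biquadratic and, if $p>0$, are totally split at $p$. Their
reductions have these fields as endomorphism algebras and are ordinary
if $p>0$, so they lie on no special curve. They give CM sets $\Sigma$
with $N$ arbitrarily large. By counting dimensions, a power $\cL^w$
with $w=O(N^{1/2})$ has a section that vanishes on $\Sigma$ and on no
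component of $S_k$. Removing the special components from its zero locus
leaves a curve of degree $O(N^{1/2})$ containing $\Sigma$. So, up to
logarithms, Theorem~\ref{thmA} is non-trivial in the largest possible
range of $d$.
\end{rem}

\begin{rem}
For a fixed curve we do not know the best exponent of $N$ in
Theorem~\ref{thmA}, but it is at least $1/2$. Let $p$ be inert in $K$,
and let $\Sigma$ be the union of the CM cycles of the canonical lifts
of the ordinary points of $S(\FF_q)$. A conjugate of such a lift still
carries the Frobenius element $\pi$. If its reduction is ordinary, then
$\pi$ or $\bar\pi$ has the same kernel as the $q$-Frobenius, so the
reduction is in $S(\FF_q)$. The other reductions are supersingular, and
by \cite{KLSS} they lie in a finite set independent of $q$. Hence
$N=O(q^2)$, whereas a geometrically irreducible non-special curve over
$\FF_q$ contains about $q$ points of $\Sigma$.
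\end{rem}

\section{Endomorphisms and isogenies.}\label{endo}
From now on, implied constants and the meaning of ``large'' depend only
on $K$, $\gc$ and $n$. Put $n_0:=8n\,\discr(O_K)$. A prime $\ell\neq p$
is {\sl admissible} if $\ell\equiv1\bmod n_0$; it is then split in $K$.

Let $A=A_y$ be the abelian surface of a point $y$ in $S(k)$, and put
$\End^0(A):=\QQ\otimes\End(A)$. A morphism $f$ is {\sl linear} if it
commutes with $K$, and {\sl antilinear} if $f\alpha=\alpha'f$ for all
$\alpha$ in $K$, where $\alpha'$ is the conjugate of $\alpha$. A fixed
totally positive element of $\gc$ polarizes all the $A_y$, and so
defines adjoints $f\mapsto f^\dagger$. For a linear morphism $f$, the
adjoint is again a morphism and $f^\dagger f$ is in $O_K$; we call it
the {\sl norm} of $f$.

The {\sl size} of $f$ in $\End^0(A)$ is $|f|:=\Tr(f^\dagger f)^{1/2}$,
the trace being taken on a Tate module. This is a submultiplicative
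euclidean norm, invariant under conjugation by linear quasi-isogenies
of rational norm. The inner product has bounded denominators on
$\End(A)$. A linear endomorphism of norm $m$ in $\ZZ$ has size
$2\sqrt m$. A {\sl special endomorphism} is an antilinear $v$ in
$\End(A)$ such that $v^2$ is a non-zero integer.

The algebra $B$ of linear elements of $\End^0(A)$ is $K$, a CM
quadratic extension of $K$, or a totally definite quaternion algebra
over $K$. The last case occurs exactly when $A$ is supersingular
\cite{Ch95}. In that case $\End^0(A)$ is central simple of dimension
$16$ over $\QQ$, and we call a quaternion $\QQ$-subalgebra of $B$ a
{\sl rational form}. By the double centralizer theorem, the rational
forms are the commutants of the algebras $K+Kv$ with $v$ special.

\begin{lem}\label{basic}
\begin{enumerate}
\item Suppose that $p>0$ is unramified in $K$. Linear endomorphisms $f$
and $g$ with $|f|\,|g|<p^{1/4}$ commute.
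\item Let $m$ be a product of $j$ distinct admissible primes. A
commutative $K$-subalgebra of $B$ contains at most $12\cdot9^j$
endomorphisms of norm $m^2$.
\item Let $A$ be supersingular. Then $B\cap\End(A)$ has discriminant
$p^{O(1)}$. A rational form generated by $f_1$ and $f_2$ in $\End(A)$
commutes with a special endomorphism of size
$\ll(p|f_1||f_2|)^{O(1)}$.
\end{enumerate}
\end{lem}
\begin{proof}
1. The Lie algebra of $A$ is free of rank one over $O_K\otimes k$, so
$u:=fg-gf$ kills it. If $u\neq0$, it is an inseparable isogeny, and
$p\leq\deg u=N_{K/\QQ}(u^\dagger u)\leq|u|^4/16\leq|f|^4|g|^4$.

2. In a CM quadratic extension of $K$ there are at most $3^{2j}$
integral ideals of relative norm $m^2$, and at most $12$ roots of unity.

3. There is an isogeny of degree $1$ or $p$ from the square of a
supersingular elliptic curve to $A$. So $\End(A)$ contains $p$ times a
maximal order and has covolume $p^{O(1)}$. Its non-zero elements have
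size $\gg1$, so by Minkowski's theorem it has a basis of elements of
size $p^{O(1)}$. In that basis, being linear, being antilinear, and
commuting with $f_i$ are systems of linear equations whose integer
coefficients are polynomially bounded in $p$ and the $|f_i|$. Both
assertions follow from Cramer's rule.
\end{proof}

For $\ell$ admissible, a {\sl line} in $A[\ell]$ is a free
$O_K/\ell O_K$-submodule of rank one. There are $(\ell+1)^2$ lines. A
line $X$ gives a point $y/X$ of $S(k)$ and a linear isogeny
$A_y\to A_{y/X}$ of norm $\ell$, with kernel $X$, respecting the level
structures. We call $y/X$ an {\sl $\ell$-neighbour} of $y$. This
defines the finite \'etale Hecke correspondence $T_\ell$, which is
symmetric because $\ell\equiv1\bmod n$. Isogenies of degree prime to
$p$ induce isomorphisms between Hodge bundles of semi-abelian models.
Hence, for every curve $C$:
\begin{equation}\label{deg}
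\deg T_\ell C\leq(\ell+1)^2\deg C .
\end{equation}

\section{Monodromy and stabilizers of branches.}\label{mono}
In this section $C\subset S_k$ is irreducible and not special, and
$\Pi$ is a finite set of admissible primes. Let $S_\Pi$ be the
pro-\'etale cover of $S_k$ that parametrizes symplectic bases of the
$\ell$-adic Tate modules, for $\ell$ in $\Pi$. The group
$G_\Pi:=\prod_{\ell\in\Pi}\SL_2(K\otimes\QQ_\ell)$ acts continuously on
it. The stabilizer of an irreducible component $\tilde C$ of the
inverse image of $C$ is closed, and contains the monodromy group of the
normalization of $C$.

\begin{lem}\label{open}
This monodromy group is open in $G_\Pi$.
\end{lem}
\begin{proof}
A closed subgroup of a product of pro-$\ell$ groups, for distinct
$\ell$, is the product of its projections. So we may assume that
$\Pi=\{\ell\}$. The generic abelian surface $A$ is defined over a
finitely generated field, and its rational Tate module is a sum
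$V_\lambda\oplus V_{\lambda'}$ over the two primes of $K$ above $\ell$.
By the theorems of Faltings and Zarhin (see \cite{Za} for $p>0$), the
connected Zariski closure of the Galois image is reductive, with
commutant $K\otimes\QQ_\ell$. So the two summands are absolutely
irreducible and non-isomorphic. As they have the same determinant,
Goursat's lemma shows that the derived group is $\SL_2\times\SL_2$.

The geometric monodromy group is normal in the Galois image. If it were
not open, it would therefore have finite image in one factor. Then $A$
would have infinitely many torsion points over a finite extension of
$k(C)$. Being simple, it would be isogenous to a constant abelian
surface, by the Lang-N\'eron theorem. Since $A$ is ordinary or $p=0$,
it would itself be geometrically constant. This contradicts $\deg C>0$.
\end{proof}

We need the following density theorem, for which see \cite[\S5]{Ch95}
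or \cite[\S9]{CO}.

\begin{thm}[Chai]\label{chai}
For $p>0$, the Hecke orbit of an ordinary point of $S(k)$ under
$\SL_2(K\otimes\Af^p)$ is Zariski dense in a component of $S_k$.
\end{thm}

The next lemma passes from all primes to a single place, using Chai's
local stabilizer principle.

\begin{lem}\label{notstable}
Let $\lambda$ be a prime of $K$ above some $\ell$ in $\Pi$. Then
$\SL_2(K_\lambda)$ does not stabilize~$\tilde C$.
\end{lem}
\begin{proof}
Suppose that it does. Being normal in $G_\Pi$, it then stabilizes all
components above $C$, and $C$ contains the $\SL_2(K_\lambda)$-Hecke
orbit of each of its points. If $p=0$ we may take $k=\CC$. By strong
approximation such an orbit is dense in a component of $S(\CC)$, a
contradiction. So let $p>0$.

We first show that $C$ is complete. At a point at infinity of its
smooth projective model, the reduction is toric. Inertia acts on the
$\lambda$-adic and $\lambda'$-adic Tate modules, in suitable bases,
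with images
$\bigl(\begin{smallmatrix}1&\ell^a\ZZ_\ell\\0&1\end{smallmatrix}\bigr)$
and
$\bigl(\begin{smallmatrix}1&\ell^{a'}\ZZ_\ell\\0&1\end{smallmatrix}\bigr)$.
The integer $a-a'$ does not change under finite extension of the local
field, so it takes only finitely many values on degenerating points of
$C$. But the element $\mathrm{diag}(\ell^{-j},\ell^j)$ of
$\SL_2(K_\lambda)$ changes it by $2j$. Hence there are no points at
infinity.

The Hasse invariant is a section of an ample line bundle, so $C$ has a
non-ordinary point $s$. It has only finitely many, so the
$\SL_2(K_\lambda)$-orbit of $s$ is finite. This forces $s$ to be
supersingular \cite{CO}. Let $B^1$ be the group of linear
quasi-isogenies of $A_s$ of norm one, and $J$ the compact group of
linear automorphisms of $A_s[p^\infty]$ of norm one. By the Serre-Tate
theorem, $J$ acts continuously on the formal completion of $S_k$ at
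$s$. The elements of $B^1$ that are units away from $\lambda$ and
respect the level structure preserve the completion of $C$. They are
dense in $J$ by strong approximation. Hence an open subgroup $J'$ of
$J$ preserves a formal branch of $C$ at $s$.

Lift this branch to the full prime-to-$p$ tower, and let $C'$ be the
irreducible component above $C$ that contains it. The stabilizer of
$C'$ in $\SL_2(K\otimes\Af^p)$ is closed and contains $B^1\cap J'$. It
also contains $\SL_2(K_\lambda)$: the tower is a limit of finite
equivariant covers of $S_\Pi$, and $\SL_2(K_\lambda)$ has no proper
subgroup of finite index. By strong approximation the stabilizer is the
whole group. This contradicts Theorem~\ref{chai}.
\end{proof}

A {\sl branch} at $y$ is an irreducible component of the formal
completion at $y$ of a curve in $S_k$. A {\sl $\Pi$-isogeny}
$\phi\colon A_y\to A_{y'}$ is a linear quasi-isogeny of rational norm
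that is an isomorphism away from $\Pi$ and respects the level
structures. It induces an isomorphism $\phi_*$ between the completions
of $S_k$ at $y$ and $y'$, which sends branches to branches. This is
compatible with composition, and the primes in $\Pi$, viewed as
isogenies, act trivially.

\begin{prop}\label{stab}
Let $\beta$ be a branch of $C$ at $y$. The $\Pi$-isogenies
$\gamma\colon A_y\to A_y$ with $\gamma_*\beta=\beta$ form, modulo
rational scalars, a finite group whose order is bounded by an absolute
constant.
\end{prop}
\begin{proof}
Let $\gamma$ be such an isogeny. Then
$\gamma_1:=\gamma^2/(\gamma^\dagger\gamma)$ has norm one and preserves
$\beta$. Lift $\beta$ to $S_\Pi$, and let $\tilde C$ be the component
containing the lift. Viewed in $G_\Pi$, the element $\gamma_1$
stabilizes $\tilde C$.

Suppose that $\gamma_1$ is not a root of unity. All its complex
conjugates have absolute value one, so it is not an algebraic integer.
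Hence, for some $\lambda$ above $\Pi$, it is diagonalizable over
$K_\lambda$ with eigenvalues of different valuations. The stabilizer of
$\tilde C$ in $\SL_2(K_\lambda)$ is open by Lemma~\ref{open}, and is
normalized by $\gamma_1$. So it contains the two unipotent groups
expanded by $\gamma_1$ and $\gamma_1^{-1}$. These generate
$\SL_2(K_\lambda)$, contrary to Lemma~\ref{notstable}.

Our group is therefore a torsion subgroup of $B^*/\QQ^*$, which embeds
in $\GL_{64}(\QQ)$. By the theorems of Burnside and Minkowski, such a
group is finite of bounded order.
\end{proof}

\section{Intersection numbers.}\label{inter}
We write $H$ for Shannon entropy. The following lemma is a well-known
form of Han's inequality.

\begin{lem}\label{han}
Let $W$ be a non-empty finite subset of a finite product of sets. For
$w$ in $W$, let $e(w)$ be the number of $i$ such that some other
element of $W$ differs from $w$ in the $i$th coordinate only. Then
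$\sum_w e(w)\leq|W|\log_2|W|$.
\end{lem}
\begin{proof}
Let $w$ be uniformly distributed on $W$. The mean of $e(w)\log2$ is at
most
$\sum_iH(w_i\mid w_j,\,j\neq i)\leq\sum_iH(w_i\mid w_j,\,j<i)=\log|W|$.
\end{proof}

\begin{prop}\label{geom}
Let $C\subset S_k$ be a reduced curve of degree $d$ without special
components, let $\Sigma\subset S(k)$ be any set with $N$ elements, and
let $z\geq2$. Suppose that each point of $C\cap\Sigma$ has an
$\ell$-neighbour in $\Sigma$ for at least $s$ admissible primes $\ell$
in $(z,2z]$. Then:
$$
s\,|C\cap\Sigma|\ll(N+N^{1/2}dz^3)\log(Nz).
$$
\end{prop}
\begin{proof}
Let $\Pi$ be the set of admissible primes in $(z,2z]$. For each $y$ in
$C\cap\Sigma$, choose a branch $\beta_y$ of $C$ at $y$ and, for $s$
primes $\ell$, an isogeny $\phi_{y,\ell}$ to an $\ell$-neighbour in
$\Sigma$. Let $b$ be the number of distinct branches among the
$\beta_y$ and the $(\phi_{y,\ell})_*\beta_y$.

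We first bound $b$ from below. Call $y$ and $y'$ equivalent if a
$\Pi$-isogeny sends $\beta_y$ to $\beta_{y'}$. Different classes
contribute disjoint sets of branches. Let $Y$ be a class and $y_0$ a
point of it. Let $\mathcal B_\ell$ be the set of lattices in the
rational $\ell$-adic Tate module of $A_{y_0}$, modulo powers of $\ell$.
Pulling back Tate modules along a $\Pi$-isogeny $\phi$ with source
$A_{y_0}$ gives an element $[\phi]$ of
$\prod_{\ell\in\Pi}\mathcal B_\ell$. This element determines the branch
$\phi_*\beta_{y_0}$. By Proposition~\ref{stab}, each branch comes from
$O(1)$ elements.

For $y$ in $Y$, choose $\psi_y$ sending $\beta_{y_0}$ to $\beta_y$. Let
$W$ consist of the $[\psi_y]$ and the $[\phi_{y,\ell}\psi_y]$. The
$[\psi_y]$ are distinct, and $[\phi_{y,\ell}\psi_y]$ differs from
$[\psi_y]$ exactly in the coordinate $\ell$. Lemma~\ref{han} gives
$s|Y|\ll|W|\log(Nz)$. Summing over the classes, we get
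$s|C\cap\Sigma|\ll b\log(Nz)$.

All our branches are centred in $\Sigma$ and belong to the reduced
curve $C':=C\cup\bigcup_{\ell\in\Pi}T_\ell C$, which has degree
$\ll dz^3$ by (\ref{deg}). Let $b_y$ be the number of branches of $C'$
at $y$. Embed $C'$ by a fixed power of $\cL$, and project it
birationally to a plane curve. The multiplicities $m_i$ of the points
of a reduced plane curve of degree $e$ satisfy
$\sum m_i(m_i-1)\leq e(e-1)$. Hence $\sum_yb_y(b_y-1)\ll d^2z^6$, and
the Cauchy-Schwarz inequality gives
$b\leq\sum_{y\in\Sigma}b_y\ll N+N^{1/2}dz^3$.
\end{proof}

\section{Galois action.}\label{galois}
The following theorem was proved for abelian fields by OpenAI
\cite{OAI}. In the form stated here it is contained in the main theorem
of Liu \cite{Liu}. As explained there, Cureton and Thorner had obtained
it with $31/32$ in place of $7/8$. That would also suffice for us, with
larger powers of the logarithms.

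\begin{thm}\label{qrh}
The Dedekind zeta function of a number field has no zero with real part
greater than $7/8$.
\end{thm}

\begin{cor}\label{primes}
Let $F$ be Galois over $\QQ$, of bounded degree and of absolute
discriminant $d_F$. If $z/(\log2d_F)^{10}$ is large, then
$\gg z/\log z$ primes in $(z,2z]$ split completely in $F$.
\end{cor}
\begin{proof}
Fix a smooth non-zero $w\geq0$ supported in $(1,2)$. The number of
zeros with imaginary part within $1$ of $t$ is $\ll\log(d_F(|t|+2))$.
So the explicit formula gives:
$$
\sum_{\mathfrak p,\,j}w(N\mathfrak p^j/z)\log N\mathfrak p
=z\int w+O(z^{7/8}\log2d_F).
$$
Higher powers, primes of higher degree and ramified primes contribute
$O(z^{1/2}\log z+\log d_F)$.
\end{proof}

Let $x$ be a CM point, and let $L$ be the quartic CM field of linear
elements of $\End^0(A_x)$. Let $M$ be its Galois closure and $\Phi$ its
CM type. Put:
$$
R:=L\cap\End(A_{\bar x}),\qquad D:=|\discr(R)|,\qquad\Lambda:=\log D.
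$$
Away from $p$, the order $R$ agrees with $L\cap\End(A_x)$. We have
$\log d_M\ll\Lambda$. Every $f$ in $R-O_K$ satisfies
$D\leq|\discr(O_K[f])|\ll|f|^4$, and by Minkowski's theorem some such
$f$ has $|f|\ll D$.

Let $e$ in $L\otimes M$ be the idempotent supported on $\Phi$. Then
$De$ is in $R\otimes O_M$, and complex conjugation on $M$ sends $e$ to
$1-e$. Let $P$ be the set of admissible primes that split completely in
$M$ and do not divide $D$. By Corollary~\ref{primes}:
\begin{equation}\label{many}
|P\cap(z,2z]|\gg z/\log z\qquad\text{if $z/\Lambda^{10}$ is large.}
\end{equation}
For each $\ell$ in $P$, choose a prime $\mathfrak l$ of $M$ above it.
It turns $e$ into an idempotent $e_\ell$ of $R\otimes\ZZ_\ell$.

For a pair $a=(y,j)$, with $j\colon R\to\End(A_y)$ an embedding over
$O_K$, we have the line $X_\ell(a):=j(e_\ell)A_y[\ell]$. Let
$\sigma_\ell a$ be $y/X_\ell(a)$ with the induced action of $R$. The
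$\sigma_\ell$ commute, and $\sigma_\ell^{-1}$ is obtained by using
$1-e_\ell$. Let $\cX$ be the orbit of $\bar x$ under the group that
they generate. The reflex norm of a uniformizer at $\mathfrak l$ is
$\ell e_\ell+(1-e_\ell)$. So, by the main theorem of complex
multiplication, the same construction applied to $x$ gives Galois
conjugates of $x$ (see \cite[\S\S6, 8]{Ed}). It commutes with reduction
because $\ell\neq p$. Hence {\sl $\cX$ is finite, and its image in
$S(k)$ is contained in the CM cycle of $x$.}

An element $f$ of $\End(A_y)$ is {\sl compatible} with $a=(y,j)$ if it
commutes with $j(e)$ in $\End(A_y)\otimes M$. A linear $f$ is
compatible if and only if it is in $j(L)$. A compatible $f$ preserves
all the $X_\ell(a)$. It can therefore be carried along the isogenies to
a compatible endomorphism, of the same size, at any other element of
$\cX$. In particular $j(L)\cap\End(A_y)=j(R)$.

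\begin{lem}\label{dio}
If $f$ is not compatible with $a$ in $\cX$, then it preserves
$X_\ell(a)$ for only $O(\Lambda+\log(2+|f|))$ primes $\ell$ in $P$.
\end{lem}
\begin{proof}
We omit $j$, and put $u:=D^2(1-e)fe$ in $\End(A_y)\otimes O_M$. If
$u=0$, then complex conjugation gives $ef(1-e)=0$, so $fe=ef$. Hence
$u\neq0$. The conjugates of the element $\Tr(u^\dagger\bar u)$ of $M$
are the squared hermitian norms of the conjugates of $u$. So they are
positive and $\ll D^4|f|^2$. If $f$ preserves $X_\ell(a)$, then
$u\bmod\mathfrak l$ kills $A_y[\ell]$, and so it is zero. Then
$\mathfrak l$ divides the non-zero algebraic integer
$c\,\Tr(u^\dagger\bar u)$, where $c$ is a fixed denominator. Now take
the norm to $\QQ$.
\end{proof}

We say that $p$ is {\sl small} for $x$ if $\bar x$ is supersingular and
$\log p\leq\Lambda^{1/20}$.

\begin{prop}\label{large}
Let $N$ be the number of points of the CM cycle of $x$. If $p$ is not
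small for $x$, then $\Lambda\ll(\log2N)^{20}$.
\end{prop}
\begin{proof}
We may assume that $D$ is large. Put $z:=\exp(\Lambda^{1/20}/10)$. For
$\ell$ in $P\cap(z,2z]$, let $\phi_\ell$ be the isogeny with kernel
$X_\ell(\bar x)$. By (\ref{many}) it suffices to show that only
$O(\Lambda)$ of these have a given target in $S(k)$.

Let $\ell_0\neq\ell_1$ be two primes with that target. For each
$\ell\neq\ell_0$ with the same target, put
$f_\ell:=\phi_{\ell_0}^\dagger\phi_\ell$. These linear endomorphisms
have size at most $4z$. They commute: either $B$ is commutative, or
$p>z^{10}$ and Lemma~\ref{basic} applies. So $f_{\ell_1}$ preserves
$X_\ell(\bar x)$, which is the $\ell$-part of the kernel of $f_\ell$.
But $f_{\ell_1}$ is not in $K$, since $\ell_0\ell_1$ is not a square in
$K$, and it is too small to be in $R-O_K$. So it is not compatible, and
Lemma~\ref{dio} applies.
\end{proof}

\section{Supersingular reduction.}\label{ss}
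In this section $p$ is small for $x$, and $D$ is large. The difficult
case is that of a biquadratic field $L$. The Galois orbit is then a
sparse part of the toric orbits studied in \cite{Zh}, and the question
is akin to the mixing conjecture of Michel and Venkatesh; see
\cite{Kh,BBR,Kim} for recent work on such problems. Our argument
follows the outline of Linnik's ergodic method \cite{EMV}. We obtain
the entropy bound that it requires by comparing scales, in the spirit
of \cite{Tao}, and by using expansion in finite groups.

Call an admissible prime {\sl good} if it is a square in $\ZZ_p$. The
good primes are those that split completely in
$\QQ(\zeta_{n_0},\sqrt p)$. We remove the other primes from $P$, and
redefine $\cX$ accordingly; (\ref{many}) remains true. There are two
cases.
\begin{itemize}
\item[I.] No special endomorphism of size at most $\exp(\Lambda^{1/3})$
is compatible with $\bar x$. The same then holds at all elements of
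$\cX$. We put $\go:=O_K$.
\item[II.] There is such an endomorphism $v$. We put $\go:=O_K[v]$. We
carry $v$ along the isogenies, and replace $\cX$ by the orbit of the
triple $(\bar x,j,v)$. This is still a finite set.
\end{itemize}
Conditions involving $v$ are to be ignored in case~I.

The commutant of $\go$ in $\End^0(A_{\bar x})$ is a totally definite
quaternion algebra, over $K$ in case~I and over $\QQ$ in case~II. Let
$\bH$ be its norm one group, viewed over $\QQ$. Let $\Omega$ be the
orbit of $\bar x$ under the Hecke action of $\bH(\Af^p)$ on the
isomorphism classes of points of $S(k)$ with an action of $\go$. By
strong approximation, $\Omega=\bH(\QQ)\backslash\bH(\Af)/U$. Here $U$
consists of the elements of $\bH(\Af)$ that are in
$\End(A_{\bar x})\otimes\hat\ZZ$ and are congruent to $1$ modulo $n$.
Our objects have no non-trivial automorphisms, so Haar measure induces
the uniform measure on $\Omega$.

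In case~I, Lemma~\ref{basic} and Eichler's mass formula give
$|\Omega|\leq p^{O(1)}$. In case~II each point of $S(k)$ carries
$O(|v|^{16})$ endomorphisms of size $|v|$, so
$|\Omega|\leq p^{O(1)}|v|^{16}$. We put:
$$
(h_0,h_1):=(\lfloor\Lambda^{1/10}\rfloor,\Lambda^{1/5})
\ \text{ in case I},\qquad
(h_0,h_1):=(\lfloor\Lambda^{1/2}\rfloor,\Lambda^{3/5})
\ \text{ in case II}.
$$
In both cases $\log|\Omega|=o(h_0)$ as $D$ tends to infinity.

\begin{lem}\label{omega}
\begin{enumerate}
\item Let $\ell$ be good and let $\omega$ be in $\Omega$, with abelian
surface $A$. The $\ell$-adic Tate module of $A$ has an idempotent
endomorphism $\varepsilon$ that commutes with $\go$ and has rank one
over $O_K\otimes\ZZ_\ell$. For each such $\varepsilon$, the quotient
$\omega/\varepsilon A[\ell]$ is in $\Omega$.
\item The image of $\Omega$ in $S(k)$ has $\gg p^{1/9}$ points.
\end{enumerate}
\end{lem}
\begin{proof}
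Let $T$ be the Tate module of $A$ at a prime $\ell'$ not dividing
$n_0p$. We claim that every element of $\ZZ_{\ell'}^*$ is the norm of
an $\go$-linear automorphism of $T$, and that the idempotent exists if
$\ell'$ splits in $K$. Only case~II needs an argument.

If $\ell'$ splits, then $T=T_1\oplus T_2$. Choose a basis of
$\QQ\otimes T_1$ adapted to the two lattices $T_1$ and $v^{-1}T_2$. The
diagonal matrices give what we want. If $\ell'$ is inert, scale $v$ so
that it preserves $T$ and is non-zero modulo $\ell'$. The sesquilinear
form $t_1\wedge vt_2$ is then non-zero modulo $\ell'$, hence non-zero
on the diagonal. So $T$ has a basis $(t,vt)$. The matrices
$\mathrm{diag}(\alpha,\alpha')$ commute with $v$, and their norms cover
$\ZZ_{\ell'}^*$. This proves the claim.

At a prime dividing $n_0p$, the number $\ell$ is the square of a scalar
congruent to $1$ modulo $n$. By the norm theorem for quaternion
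algebras and strong approximation, $A$ therefore has an $\go$-linear
quasi-isogeny $\gamma$ of norm $\ell$ that is a unit away from $\ell$
and is congruent to $1$ modulo $n$. The quotient in part~1 is obtained
from $\omega$ by the element
$\gamma(\ell^{-1}\varepsilon+1-\varepsilon)$ of $\bH(\QQ_\ell)$.

For part~2 we may assume that $p$ is large. Take an admissible $\ell$
of order of magnitude $p^{1/9}$, and a nilpotent $\go$-linear
endomorphism $u$ of the $\ell$-adic Tate module that is not divisible
by $\ell$. The elements $1+iu/\ell$ of $\bH(\QQ_\ell)$, for
$0\leq i<\ell$, give distinct lattices. They define quasi-isogenies
$\phi_i$ of norm one to elements of $\Omega$. Fix $i$, and let $\phi_j$
run through those with the same target in $S(k)$ as $\phi_i$. The
$\ell\phi_i^{-1}\phi_j$ are distinct linear endomorphisms of norm
$\ell^2$. By Lemma~\ref{basic} they commute, and there are at most
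$108$ of them.
\end{proof}

By part~1, forgetting $j$ gives a map $Z\colon\cX\to\Omega$.

\begin{thm}\label{surj}
The map $Z$ is surjective.
\end{thm}

We will use the following form of the expansion theorem of Bourgain and
Gamburd \cite{BG}.

\begin{thm}[Bourgain-Gamburd, Varj\'u]\label{exp}
For each $\eta_0>0$ there is $\eta_1>0$ such that the following holds
for all sufficiently large primes $r$. Let $\Gamma$ be $\SL_2(\FF_r)$
or $\SL_2(\FF_r)^2$. Let $\kappa$ be a symmetric probability measure on
$\Gamma$ that gives mass at most $r^{-\eta_0}$ to each coset of each
proper subgroup. Then $\kappa$ acts with norm at most $r^{-\eta_1}$ in
every unitary representation without non-zero invariant vectors.
\end{thm}

Indeed, the hypothesis passes to convolution powers. The flattening
theorem \cite[Thm.~3]{Va} then shows that a bounded convolution power
has $\ell^2$-norm at most $|\Gamma|^{-1/2+1/100}$. The conclusion
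follows from Plancherel's formula, since non-trivial irreducible
representations have dimension at least $(r-1)/2$.

Put $z:=\Lambda^{100}$, and let $P_0$ be the set of primes in
$P\cap(z,2z]$ that do not divide $v^2$. Then $|P_0|\geq z^{9/10}$. For
$r$ in $P_0$, the number $q_r$ of $\go$-stable lines in the $r$-torsion
is $(r+1)^2$ in case~I and $r+1$ in case~II. All these lines come from
idempotents as in Lemma~\ref{omega}. For $I\subset P_0$, let $\Omega_I$
be the set of $\omega$ in $\Omega$ equipped with an $\go$-stable line
for each prime in $I$.

Let $a$ be uniformly distributed on $\cX$. Its distribution is
invariant under all the $\sigma_\ell$. We consider the random element
$Z_I(a):=(Z(a),(X_\ell(a))_{\ell\in I})$ of $\Omega_I$, and put:
$$
\delta(h):=\EE_{I,r}\bigl(\log q_r-H(X_r\mid Z_I)\bigr).
$$
The mean is over the subsets $I$ of $P_0$ with $h$ elements and the $r$
in $P_0-I$. The function $\delta$ is non-decreasing, and
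$0\leq\delta(h)\leq3\log z$.

\begin{prop}\label{entropy}
We have $\delta(h_0)\ll1$.
\end{prop}
\begin{proof}
We will find an absolute constant $\theta>0$ such that:
\begin{equation}\label{scale}
(1+\theta)\delta(h)\leq\delta(21h)+O(1)\qquad(h_0\leq h\leq h_1).
\end{equation}
This can be iterated $\gg\log\Lambda$ times, starting from $h_0$. Since
$\delta\ll\log\Lambda$, the proposition follows.

\smallskip\noindent{\sl Step 1: reformulation.}
Choose at random disjoint subsets $I$ and $J$ of $P_0$, with $h$ and
$20h$ elements, and then $r$ in $P_0$ outside both. Put
$m:=\prod_{\ell\in J}\ell$ and $\sigma_J:=\prod_{\ell\in J}\sigma_\ell$.
Let $w:=(Z_I(a),Z_I(\sigma_Ja))$, and let $\phi$ be the isogeny of norm
$m$ from $Z(a)$ to $Z(\sigma_Ja)$. Knowing $(w,\phi)$ is the same as
knowing $Z_{I\cup J}(a)$. If $X:=X_r(a)$, then $X_r(\sigma_Ja)=\phi X$.

For given $I$, $J$ and $r$, let $\nu$ be the law of $X_r(a)$ given
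$Z_I(a)$. Let $\nu'$ be the law of $X_r(\sigma_Ja)$ given
$Z_I(\sigma_Ja)$, and let $\rho$ be the law of $X_r(a)$ given
$(w,\phi)$. Note that $\nu$ and $\nu'$ are determined by $w$. Put:
$$
W:=\frac{\sqrt{\nu(X)\,\nu'(\phi X)}}{\rho(X)}\,(q_r\nu(X))^\theta .
$$
By invariance, $\log\nu(X)$ and $\log\nu'(\phi X)$ have the same mean.
Hence:
$$
\EE\log W=(1+\theta)\delta(h)-\delta(21h).
$$
The Cauchy-Schwarz inequality gives $\EE W\leq z^{3\theta}$. We will
construct an event $\cG$ of probability $1-O(z^{-1/4})$ such that
$\EE(1_\cG W)\leq3$. Jensen's inequality, applied on $\cG$ and on its
complement, then gives $\EE\log W\leq O(1)$, which is (\ref{scale}).

\smallskip\noindent{\sl Step 2: single isogenies have small probability.}
The pairs $\sigma_J(\bar x,j)$, for varying $J$, are distinct.
Otherwise we would get an element of $R-O_K$ of size at most
$2(2z)^{20h}=D^{o(1)}$. So each pair $(y,j)$ has probability at most
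$\binom{|P_0|}{20h}^{-1}\leq z^{-17h}$.

Let $a'$ be an independent copy of $a$, and fix $f$ in $R-O_K$ of size
$\ll D$. Suppose that $Z_J(a)=Z_J(a')$, and let $j$ and $j'$ be the two
embeddings of $R$. Then $j'(f)$ preserves $X_\ell(a)$ for all $\ell$ in
$J$. If $j'(f)$ is compatible with $a$, then $j'$ is $j$ or its
conjugate. If not, then by Lemma~\ref{dio} the set $J$ lies in a set of
$O(\Lambda)$ primes determined by $a$ and $a'$. So the probability that
$Z_J(a)=Z_J(a')$ is at most
$2z^{-17h}+(O(\Lambda)/|P_0|)^{20h}\leq z^{-16h}$.

The variable $w$ takes at most $z^{6h}$ values. Hence, outside an event
of probability $O(z^{-2h})$, the observed value of $Z_J$ has
probability at most $z^{-14h}$, and that of $w$ at least $z^{-8h}$. Let
$\mu_w$ be the law of $\phi$ given $w$, and discard the $\phi$ with
$\mu_w(\phi)>z^{-6h}$. We have shown that this costs probability
$O(z^{-2h})$.

By Lemma~\ref{basic}, a $K$-plane of linear quasi-isogenies contains at
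most $12\cdot9^{20h}$ isogenies of norm $m$: multiply by the adjoint of
one of them. So the remaining $\phi$ in any $K$-plane have total mass
at most $z^{-3}$.

\smallskip\noindent{\sl Step 3: decomposition.}
Fix $I$, $J$ and $w$. Let $A$ be the source of $\phi$, and $B$ its
algebra of linear endomorphisms. We divide the remaining $\phi$ into
{\sl pieces}.

In case~I we remove, as long as possible, the isogenies in a set
$\phi_0B_0$, where $B_0$ is a rational form and these isogenies have
remaining mass at least $z^{-1}$. Each removed set is a {\sl rational}
piece. What is left is the {\sl general} piece, which we discard if its
mass is below $z^{-1/2}$. In case~II all the $\phi$ commute with $\go$.
They form a single rational piece, which we discard if its mass is
below $z^{-1}$.

Let $\mu$ be the probability measure induced on a piece. It gives mass
at most $z^{-2}$ to each $K$-plane. For the general piece, it gives
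mass at most $z^{-1/2}$ to each set $\phi_0B_0$.

To a rational piece we attach a special endomorphism $u$ of $A$
commuting with $B_0$. In case~II we take $u=v$. In case~I the piece
contains $K$-independent elements $\phi_0,\phi_1,\phi_2$, and $B_0$ is
generated by $\phi_0^\dagger\phi_1$ and $\phi_0^\dagger\phi_2$. By
Lemma~\ref{basic} we can take
$\log|u|\ll\log(pm)\ll\Lambda^{1/5}\log\Lambda$. By the definition of
case~I, this $u$ is not compatible with $a$.

For the general piece, let $\Gamma\cong\SL_2(\FF_r)^2$ be the group of
linear automorphisms of $A[r]$ of determinant one, and let $\cO$ be the
set of all lines. For a rational piece, discard the $O(\Lambda)$ primes
$r$ dividing $u^2$, and let $\Gamma\cong\SL_2(\FF_r)$ be the subgroup
commuting with $u$. Let $\cO$ be the set of lines that are $u$-stable
in case~II, and the set of lines that are not $u$-stable in case~I.

In each case $\Gamma$ is transitive on $\cO$, because $\SL_2(\FF_r)$ is
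doubly transitive on the projective line. Also $|\cO|\geq q_r/2$. For
given $a$, $I$ and $J$, the line $X_r(a)$ is in $\cO$ for all but
$O(\Lambda)$ primes $r$, by Lemma~\ref{dio}.

\smallskip\noindent{\sl Step 4: expansion.}
Fix a piece. Let $\phi_0,\ldots,\phi_3$ be independent with law $\mu$,
and put $g_i:=\phi_0^{-1}\phi_i$. The $g_i$ have norm one, and the
$mg_i$ are endomorphisms. Their reductions modulo $r$ lie in $\Gamma$.
Let $\kappa$ be the law of $g_1$ in $\Gamma$; it is symmetric.

By Dickson's classification and Goursat's lemma, each proper subgroup
of $\Gamma$ has a subgroup $\Gamma'$ of index at most $60$ of one of
the following kinds:
\begin{itemize}
\item[(a)] in one factor, the elements of $\Gamma'$ have a common
eigenvector over $\overline{\FF}_r$;
\item[(b)] the piece is general, and the elements of $\Gamma'$ have the
same trace in both factors.
\end{itemize}
Suppose that $g_1$, $g_2$ and $g_3$ lie in such a $\Gamma'$. In
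case~(a), the norm of $g_1g_2-g_2g_1$ vanishes modulo a prime above
$r$. In case~(b), $\tau-\tau'$ vanishes modulo $r$ for the reduced
trace $\tau$ of each product of at most three of the $g_i$. These
elements of $K$ have height $m^{O(1)}$. So this happens for only
$O(\log m)=O(\Lambda)$ primes $r$, unless the corresponding equalities
hold in $K$.

If they hold in case~(a), then $g_1$ and $g_2$ commute, as $B$ is a
division algebra. Then $\phi_0,\phi_1,\phi_2$ lie in a $K$-plane, which
has probability at most $2z^{-2}$. Suppose that they hold in case~(b),
and that $g_1$ and $g_2$ do not commute. Then $1,g_1,g_2,g_1g_2$ span a
rational form $B_0$, and $g_3$ is in $B_0$ because the trace form is
non-degenerate. This has probability at most $z^{-1/2}$.

We average over $r$ and apply Markov's inequality. After discarding a
proportion $O(z^{-1/4})$ of the primes $r$, the probability that
$g_1,g_2,g_3$ lie in some $\Gamma'$ is at most $z^{-1/4}$. If the four
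$\phi_i$ lie modulo $r$ in one coset $\psi\Gamma'$, then the $g_i$ lie
in $\Gamma'$. So each such coset has $\mu$-mass at most $z^{-1/16}$.
Hence each coset of a proper subgroup has $\kappa$-mass at most
$60z^{-1/16}$, and Theorem~\ref{exp} applies.

All the $\phi$ in the piece map $\cO$ onto the same set $\cO'$. Let
$\mathcal T\colon\ell^2(\cO)\to\ell^2(\cO')$ be the $\mu$-average of
the induced maps. Then $\mathcal T^*\mathcal T$ is the action of
$\kappa$. So $\mathcal T$ has norm at most $z^{-\eta}$ on functions of
mean zero, for an absolute constant $\eta$ in $(0,1)$.

\smallskip\noindent{\sl Step 5: conclusion.}
Let $\cG$ be the event that neither $\phi$ nor $r$ has been discarded
and that $X$ is in $\cO$. It has probability $1-O(z^{-1/4})$. Take
$\theta:=\eta/3$, and put $F:=\nu^{1/2}(q_r\nu)^\theta$ and
$F':=\nu'^{1/2}$. By concavity, $\|F\|_1$ and $\|F'\|_1$ are at most
$q_r^{1/2}$. Moreover $\|F\|_2\leq z^{3\theta}$ and $\|F'\|_2=1$.
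Condition on $I$, $J$, $w$, the piece, and a prime $r$ that has not
been discarded. The conditional mean of $1_\cG W$ is at most:
$$
\sum_\phi\mu(\phi)\sum_{X\in\cO}F(X)F'(\phi X)
\leq\frac{\|F\|_1\|F'\|_1}{|\cO|}+z^{-\eta}\|F\|_2\|F'\|_2\leq3.
$$
This is what Step~1 requires.
\end{proof}

To finish, we show that avoiding a single element of $\Omega$ would
cost more entropy than Proposition~\ref{entropy} allows. The passage
from mixing to multiple mixing below is modelled on \cite{BEG}. High
moments of averages over split primes also occur in \cite{Kim}.

\begin{prf}{Proof of Theorem~\ref{surj}}
Put $h:=h_0$. By the chain rule, the mean of $\log|\Omega_I|-H(Z_I)$
over the $I$ with $h$ elements is at most $\log|\Omega|+h\delta(h)$.
Hence there is such an $I$ with:
\begin{equation}\label{dense}
|Z_I(\cX)|\geq e^{-c_1h}|\Omega_I|,\qquad c_1\ll1.
\end{equation}

Let $I'\subset I$. For $\ell$ in $I'$, averaging over the quotients by
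$\go$-stable lines gives a self-adjoint operator on the functions on
$\Omega_{I-I'}$. This set is of the form
$\bH(\QQ)\backslash\bH(\Af)/U'$, and the square of the operator is a
spherical Hecke operator at $\ell$. By the Jacquet-Langlands
correspondence, the functions of mean zero come from cuspidal
representations of $\GL_2$ over $K$ or $\QQ$. The Satake parameters of
these have absolute value at most $\ell^{1/4}$ by \cite{GJ}. So the
operator has norm at most $\ell^{-1/5}$ on functions of mean zero. The
product $\mathcal T_{I'}$ of these operators therefore has norm at most
$z^{-|I'|/5}$ there.

Suppose that $\omega_0$ is not in $Z(\cX)$, and put
$f:=1_{\{\omega_0\}}-1/|\Omega|$. For $\xi$ in $\Omega_I$ and
$J\subset I$, let $\xi_J$ in $\Omega$ be the quotient by the lines
indexed by $J$. By the Gilbert-Varshamov bound there is a family
$\mathcal J$ of at least $e^{h/8}$ subsets of $I$, any two of which
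differ in at least $h/4$ elements. Put:
$$
F(\xi):=\frac1{|\mathcal J|}\sum_{J\in\mathcal J}f(\xi_J).
$$
If $\xi=Z_I(a)$, then $\xi_J=Z(\sigma_Ja)$. So $F=-1/|\Omega|$ on
$Z_I(\cX)$.

Fix an even $t>20c_1$, and let $\xi$ be uniform on $\Omega_I$. Let
$J_1,\ldots,J_t$ be in $\mathcal J$, with $J_1$ different from all the
others. For $E\subset\{1,\ldots,t\}$, put
$m(E):=\EE\prod_{i\in E}f(\xi_{J_i})$. Suppose that $E$ contains $1$
and another element. By the pigeonhole principle there is a set $I'$ of
at least $2^{-t}h/4$ primes $\ell$ for which
$\{i\in E\mid\ell\in J_i\}$ is one and the same non-empty proper subset
$E'$ of $E$. Then, as an inner product on $\Omega_{I-I'}$:
$$
m(E)=\Bigl\langle\mathcal T_{I'}\prod_{i\in E'}f(\xi_{J_i-I'}),
\prod_{i\in E-E'}f(\xi_{J_i})\Bigr\rangle .
$$
This differs from $m(E')\,m(E-E')$ by at most $z^{-|I'|/5}$. We repeat
the argument with the part that contains $1$. Since $m(\{1\})=0$, we
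find that $|m(\{1,\ldots,t\})|\leq tz^{-2^{-t}h/20}$.

At most $t^t|\mathcal J|^{t/2}$ tuples have no entry that occurs
exactly once. Hence:
$$
\EE F^t\leq t^te^{-th/16}+tz^{-2^{-t}h/20}.
$$
As $\log|\Omega|=o(h)$ and $z$ tends to infinity with $D$, we get
$|Z_I(\cX)|/|\Omega_I|\leq|\Omega|^t\,\EE F^t\leq e^{-th/20}$ for $D$
large. This contradicts (\ref{dense}).
\end{prf}

\section{Proof of the main results.}\label{final}
The last two sections combine into a statement in which neither the
discriminant nor the characteristic appears.

\begin{prop}\label{arith}
Let $\Sigma$ be a CM set with $N$ elements, and suppose that
$z/(\log2N)^{200}$ is large. Then each point of $\Sigma$ has an
$\ell$-neighbour in $\Sigma$ for $\gg z/\log z$ admissible primes
$\ell$ in $(z,2z]$.
\end{prop}
\begin{proof}
Write the point as $\bar x$, where the CM cycle of $x$ is contained in
$\Sigma$. Suppose first that $D$ is bounded or that $p$ is not small
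for $x$. Then $\Lambda\ll(\log2N)^{20}$ by Proposition~\ref{large}. The
points $\sigma_\ell\bar x$ with $\ell$ in $P$ are neighbours in
$\Sigma$, and (\ref{many}) gives enough of them.

Otherwise, $\Sigma$ contains the image of $\Omega$, by
Theorem~\ref{surj}. Lemma~\ref{omega} shows that $\bar x$ has an
$\ell$-neighbour in $\Sigma$ for every good $\ell$, and that
$\log p\ll\log2N$. Now apply Corollary~\ref{primes} to
$\QQ(\zeta_{n_0},\sqrt p)$.
\end{proof}

We can now prove Theorem~\ref{thmA}. Put $z:=(N/d^2)^{1/6}$, so that
$N/z=d^{1/3}N^{5/6}$ and $N^{1/2}dz^3=N$. If $z\ll(\log2N)^{200}$, then
the trivial bound $|C\cap\Sigma|\leq N$ is sufficient. Otherwise,
Propositions~\ref{arith} and~\ref{geom} give:
$$
\frac{z}{\log z}\,|C\cap\Sigma|\ll N\log(Nz),
$$
and hence $|C\cap\Sigma|\ll d^{1/3}N^{5/6}(\log2N)^2$. This proves
Theorem~\ref{thmA}.

Finally, let $\Sigma$ be a CM set contained in $C$. Theorem~\ref{thmA}
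gives $N\ll d^2(\log2N)^{1200}$. It follows that $\log2N\ll\log2d$, and
so $N\ll d^2(\log2d)^{1200}$. This holds for every finite union of CM
cycles contained in $C$, which proves Theorem~\ref{thmB}.

\end{document}
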